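\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathcal E}
\newcommand{\D}{\mathcal D}
\newcommand{\eps}{\varepsilon}
\newcommand{\hs}[1]{\|#1\|_{\mathrm{HS}}}
\newcommand{\lo}{\bar\Pi}
\newcommand{\Ze}{Z_{\mathrm{eff}}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ran}{Ran}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Ex}{Ex}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator*{\osc}{osc}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title[Incomplete screening in graphene]{Incomplete screening of a large out-of-plane charge in the Hartree-Fock theory of graphene}
\author{Claude}
\date{Autonomous unpublished manuscript}

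\begin{abstract}
Thomas-Fermi theory predicts that a neutral graphene sheet screens an off-layer point charge $Z$ completely. Physical arguments based on the Dirac equation predict instead that a fixed critical charge is left over. We prove that neither happens in Hartree-Fock theory, which retains the Dirac sea and the exchange energy. For every fixed coupling constant below an explicit threshold, the net charge within distance $Z^\tau$, $\tau>1$, is asymptotic to $q(\tau)\log Z$ as $Z\to\infty$, where $q$ solves an explicit differential equation. For $Z$ outside a set of finite measure, the charge left unscreened at infinity is $(\kappa+o(1))\log Z$. The constant $\kappa>0$ is explicit and depends only on the number of Dirac cones.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

At the neutrality point, the electrons in graphene behave as massless Dirac fermions whose negative energy states are all filled. There are no free carriers, but there is no gap either, so an external charge can draw electrons out of the Dirac sea. This effect becomes non-perturbative when the ratio $\beta$ of the charge to the Fermi velocity, in units $e=\hbar=1$, exceeds $1/2$. Clusters of ions on graphene reach this supercritical regime \cite{Wang}. The basic question is how much of a large charge remains visible from far away.

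The first answer came from the Thomas-Fermi theory of DiVincenzo and Mele \cite{DM}. Katsnelson \cite{Kat} found that in this theory the net charge within distance $r$ decays like $1/\log r$, with a coefficient independent of the impurity. Moroz and Muratov \cite{MM} proved this universal decay and the exact cancellation of the charge. However, the semiclassical approximation fails once the net charge is close to the critical one. Shytov, Katsnelson and Levitov \cite{SKL} derived a formal flow equation for the net charge from the Coulomb-Dirac operator, and concluded that screening stops at $\beta=1/2$. Fogler, Novikov and Shklovskii \cite{FNS} combined these predictions with an inner region of almost perfect screening; see also \cite{KS}. In the resulting picture the unscreened charge does not depend on $Z$.

These arguments keep the Fermi velocity fixed. The exchange interaction with the Dirac sea makes it grow logarithmically with the length scale \cite{GGV}. Hainzl, Lewin and Sparber \cite{HLS} established this in Hartree-Fock theory, constructed ground states in the presence of defects and computed the linear response. Biswas, Sachdev and Son \cite{BSS} studied the effect of the running velocity on a weak impurity, and left open the case of a strong one.

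In this paper we determine the nonlinear response of the Hartree-Fock ground state to a large point charge. We prove that the flow equation of \cite{SKL} becomes exact as $Z\to\infty$, provided that the running velocity is inserted into it. The bare coupling is kept fixed. The solution starts from the Thomas-Fermi law of \cite{Kat,MM} and stops at a charge that is a universal multiple of $\log Z$. We are not aware of an earlier statement of this law, even at a formal level.

The main difficulty is that a charge of order $\log Z$ has to be identified at the edge of a cloud of about $Z$ electrons. The energy is not convex, its minimizers need not be radial, and there is no comparison principle. Moreover, the core of the cloud may carry many orbitals with energy almost zero, and these could hybridize with the Dirac sea at very distant scales. We first control the exterior by weighted energy estimates, in the spirit of the work of Lieb \cite{Lieb84} and Solovej \cite{Sol} on atoms. We then identify the number of electrons in a range of scales with an index, which is computed by Szeg\H o's theorem. The orbitals in the core are handled by the Coulomb gap inequality of Efros and Shklovskii \cite{ES}, in the Hartree-Fock form used in \cite{BLLS}.

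Section \ref{s:model} introduces the model and states the results. Section \ref{s:var} treats existence and two consequences of minimality. Section \ref{s:apriori} contains the a priori estimates. In section \ref{s:count} we count the screening electrons and prove the main theorems.

\paragraph{\bf Notations} We write $f\lesssim g$ if $f\le Cg$ with $C$ independent of $Z$, of the ground state and of the length scale, and $f\sim g$ if $f\lesssim g\lesssim f$. In all estimates $Z$ is large. We denote by $\|\cdot\|$ the $L^2$ norm or the operator norm, and by $\hs{\cdot}$ the Hilbert-Schmidt norm. Also $p=-i\nabla$, $\langle p\rangle=(1+|p|^2)^{1/2}$ and $B_r=\{|x|<r\}$. We fix a radial $\chi\in C_c^\infty(\R^2;[0,1])$ equal to $1$ near the origin, and put $\chi_r=\chi(\cdot/r)$.

\section{Model and main results}\label{s:model}

The one-particle space is $L^2(\R^2;\mathbb C^2\otimes\mathbb C^g)$, where $g\ge1$ counts the Dirac cones with spin ($g=4$ for graphene). Let $S=\boldsymbol\sigma\cdot p/|p|$ and $P_\pm=\frac12(1\pm S)$. Charges in the layer interact through
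\begin{equation}
\hat w(k)=\frac{2\pi}{|k|+|k|^2},\qquad w(x)=\int_0^\infty\frac{e^{-s}\,ds}{\sqrt{|x|^2+s^2}} .
\end{equation}
This is Coulomb's law in a sheet whose bound electrons are polarizable, known as the Rytova-Keldysh potential \cite{CTR}. The polarizability fixes the unit of length, and $(1+|x|)^{-1}\lesssim w\le|x|^{-1}$. A point charge $Z$ at a fixed height $d>0$ creates in the layer the potential $w*\nu$, where
\[
\nu(x)=Z\nu_1(x),\qquad \nu_1(x)=\frac{d}{2\pi(d^2+|x|^2)^{3/2}} .
\]

As in \cite{HLS}, the Fock operator of the free Dirac sea $P_-$ is the sum of $v_F\boldsymbol\sigma\cdot p$ and the operator with kernel $\frac12w(x-y)S(x,y)$. After an angular integration it reads $\D=E(|p|)S$, with
\begin{equation}\label{e:v}
E(k)=kv(k),\quad v(k)=v_F+\frac12\int_0^\infty\frac{h(1/\xi)}{1+k\xi}\,d\xi,\quad h(\lambda)=\frac d{d\lambda}\int_0^{2\pi}|\lambda-e^{i\vartheta}|\frac{d\vartheta}{2\pi}.
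\end{equation}
A state is a density matrix $P_-+Q$, where $-P_-\le Q\le P_+$. Its energy relative to the sea is
\begin{equation}\label{e:E}
\E_Z(Q)=T(Q)+\tfrac12\,\mathcal C(\nu-\rho_Q)-\tfrac12\Ex(Q).
\end{equation}
Here $\rho_Q$ is the density of $Q$ (see section \ref{s:var}), and
\begin{gather*}
T(Q)=\tr E^{1/2}(P_+QP_+-P_-QP_-)E^{1/2},\\
\mathcal C(f)=\iint w(x-y)f(x)f(y),\qquad \Ex(Q)=\iint w(x-y)|Q(x,y)|^2 .
\end{gather*}
Up to a constant, this is the energy of \cite{HLS} with the momentum cutoff replaced by the softening of $w$ at short distances. We minimize it over all $Q$ with $T(Q)<\infty$, with no constraint on the charge. A {\em ground state} is a minimizer for which $P_-+Q$ is a projection. Throughout the paper the bare velocity is fixed and satisfies
\begin{equation}\label{e:vF}
v_F>C_K:=\frac{\Gamma(1/4)^2}{2\Gamma(3/4)^2}\approx4.38 .
\end{equation}

\begin{theorem}\label{t:exist}
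For every $Z\ge0$ there exists a ground state.
\end{theorem}

For a ground state with density $\rho$, the net charge within distance $r$ is
\[
\Ze(r):=Z-\langle\rho,\chi_r\rangle .
\]
To describe it we need the function found in \cite{SKL},
\[
F(\beta):=\frac1\pi\sum_{J\in\mathbb Z+1/2}\big(\beta^2-J^2\big)_+^{1/2},\qquad\beta\ge0 .
\]
It vanishes for $\beta\le1/2$ and is asymptotic to $\beta^2/2$ at infinity. Let $q$ be the positive solution of
\begin{equation}\label{e:flow}
q'(\tau)=-gF\big(4q(\tau)/\tau\big)\quad\text{for }\tau>1,\qquad q(1^+)=+\infty .
\end{equation}
In terms of $\beta=4q/\tau$ the equation is separable, and its unique solution is given by $\log\tau=\int_\beta^\infty(b+4gF(b))^{-1}db$. Hence $q(\tau)=\kappa$ for all $\tau\ge\tau_*$, where
\begin{equation}\label{e:kappa}
\tau_*:=\exp\int_{1/2}^\infty\frac{db}{b+4gF(b)},\qquad \kappa:=\frac{\tau_*}8 .
\end{equation}
For $g=4$ one finds $\tau_*\approx1.25$ and $\kappa\approx0.16$. The next two theorems hold uniformly in the choice of the ground state.

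\begin{theorem}\label{t:flow}
Let $R_*=Z/\log^2Z$. For $1\le r\le R_*$,
\begin{equation}\label{e:metal}
\Big|\Ze(r)-\int_{\R^2}\nu\,(1-\chi_r)\Big|\lesssim\frac Zr\Big(\frac r{R_*}\Big)^{1/10}.
\end{equation}
Moreover, locally uniformly in $\tau\in(1,\infty)$,
\begin{equation}\label{e:limit}
\lim_{Z\to\infty}\frac{\Ze(Z^\tau)}{\log Z}=q(\tau).
\end{equation}
\end{theorem}

\begin{theorem}\label{t:main}
There is a set $\mathcal N\subset(0,\infty)$ of finite Lebesgue measure such that, for $Z\notin\mathcal N$, the limit \eqref{e:limit} is uniform on $[1+\delta,\infty)$ for every $\delta>0$. In particular, as $Z\to\infty$ outside $\mathcal N$,
\[
\liminf_{r\to\infty}\Ze(r)=(\kappa+o(1))\log Z,\qquad\limsup_{r\to\infty}\Ze(r)=(\kappa+o(1))\log Z .
\]
\end{theorem}

Thus screening is incomplete, and the unscreened charge is unbounded in $Z$. Its leading term does not depend on $d$ or $v_F$.

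\begin{remark}
At distance $Z^\tau$ the velocity is $v\approx\frac\tau4\log Z$, so $4q/\tau$ is the local value of $\beta$. There are four regimes.
\begin{itemize}
\item For $r\ll R_*$, the bound \eqref{e:metal} gives the perfect conductor law predicted in \cite{FNS}.
\item As $\tau\downarrow1$ we have $q(\tau)\approx1/(8g(\tau-1))$. This is the Thomas-Fermi law $\Ze(r)\approx2v^2/(g\log(r/R_*))$ of \cite{Kat,MM}, with $v=\frac14\log Z$.
\item For $1<\tau<\tau_*$ the angular momentum channels become subcritical one after another.
\item Beyond $Z^{\tau_*}$ no further screening occurs to leading order.
\end{itemize}
\end{remark}

\begin{remark}
We do not know whether $\mathcal N$ can be removed, and we do not claim that $\Ze(r)$ converges for fixed $Z$. Condition \eqref{e:vF} means that the bare coupling $1/v_F$ is below about $0.228$. It is stronger than the condition $v_F\ge C_K/2$ that makes $\E_Z$ nonnegative.
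\end{remark}

\section{Variational setting at the neutrality point}\label{s:var}

\subsection{Velocity, exchange and density}
The function $h$ in \eqref{e:v} is the derivative of an even convex function. It increases from $0$ to $1$, and $h(\lambda)=\lambda/2+O(\lambda^3)$. It follows that $v\ge v_F$ is decreasing, that $E$ is increasing, and that
\begin{equation}\label{e:vest}
v(k)=\tfrac14\log(1/k)+O(1)\quad(k\le1),\qquad|(k\partial_k)^nv(k)|\le C_n\quad(n\ge1).
\end{equation}
In particular $|E(|p|)-E(|p'|)|+|\D(p)-\D(p')|\lesssim E(|p-p'|)$.

Kato's inequality \cite{Herbst} states that $|x|^{-1}\le C_K|p|$. Let $X_B$ be the operator with kernel $w(x-y)B(x,y)$, and put $\alpha_0=C_K/v_F<1$. Applying the inequality and its dual form in one variable gives
\begin{equation}\label{e:kato}
\Ex(B)\le\alpha_0\hs{E^{1/2}B}^2,\qquad\hs{X_B|p|^{-1/2}}^2\le C_K\Ex(B).
\end{equation}
Since $w$ has only a logarithmic singularity, we also have $\hs{X_B\langle p\rangle^{-1/4}}^2\lesssim\Ex(B)$.

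The constraint on $Q$ is equivalent to $Q^2\le G:=P_+QP_+-P_-QP_-$, with equality when $P_-+Q$ is a projection. Therefore $\Ex(Q)\le T(Q)$. The density is defined, as in \cite{HLS}, by $\rho_Q=\rho^++\rho^-+\rho^o$. Here $\rho^\pm$ are the densities of $P_\pm QP_\pm$, and $\langle\rho^o,f\rangle=2\Re\tr(P_+fP_-Q)$. We have $\rho^\pm\in L^{3/2}$ by Daubechies' inequality \cite{Dau},
\begin{equation}\label{e:LT}
\int\rho_\Gamma^{3/2}\lesssim\tr|p|\Gamma\qquad(0\le\Gamma\le1).
\end{equation}
Also $\rho^o\in\dot H^{-1/2}$, because $|S(p)-S(p')|\lesssim\min(1,|p-p'|/|p|)$ gives $\hs{|p|^{-1/2}P_+fP_-}\lesssim\|f\|_{\dot H^{1/2}}$. Finally, $\mathcal C/2\pi$ is understood as the square of the dual norm of $\dot H^{1/2}\cap\dot H^1$.

\subsection{Existence and the Euler-Lagrange equation}
For a minimizer $Q$ we write
\[
\varphi=w*(\nu-\rho),\quad X=X_Q,\quad W=\varphi+X,\quad H=\D-W,\quad\gamma_\mp=P_\mp\pm Q .
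\]
Since $\varphi\in\dot H^{1/2}\cap\dot H^1\subset L^s$ for $4\le s<\infty$, the operator $W\langle p\rangle^{-1/4}$ is compact. Thus $H$ is self-adjoint on $H^1$. The harmonic extension $U$ of $\varphi$ to $\R^3_+$ satisfies
\begin{equation}\label{e:poisson}
\int_{\R^3_+}\nabla U\cdot\nabla f+\int_{\R^2}\nabla\varphi\cdot\nabla f=2\pi\langle\nu-\rho,f\rangle
\end{equation}
for all $f\in\dot H^1(\R^3_+)$ with trace in $\dot H^1(\R^2)$.

\begin{proposition}\label{p:exist}
A ground state exists. For every ground state, $\gamma_\pm$ commute with $H$ and $\pm H\gamma_\pm\ge0$. For large $Z$,
\begin{equation}\label{e:global}
T(Q)+\int_{\R^3_+}|\nabla U|^2+\int_{\R^2}|\nabla\varphi|^2\lesssim Z^{7/4}.
\end{equation}
\end{proposition}

\begin{proof}
Along a minimizing sequence $T(Q_n)$ is bounded. We may assume that $Q_n\to Q$ weakly and that the densities converge as distributions. The Coulomb term is lower semicontinuous.

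Let $\mathcal F$ be a finite rank projection whose range consists of functions with Fourier transforms in $C_c^\infty(\R^2\setminus\{0\})$, and let $R_n=Q_n-Q$. Since $G_n\ge Q_n^2$,
\[
T(Q_n)\ge\tr\mathcal FE^{1/2}GE^{1/2}+\hs{(1-\mathcal F)E^{1/2}R_n}^2+o(1).
\]
Also $\Ex(Q_n)=\Ex(Q)+\Ex(R_n)+o(1)$. The kernel of $E^{-1/2}\mathcal FE^{1/2}R_n$ is a finite sum of terms $f(x)\overline{h_n(y)}$ with $h_n\rightharpoonup0$ in $H^{1/2}$. Their exchange energies $\int(w*|f|^2)|h_n|^2$ tend to zero. Hence $\Ex(R_n)\le\hs{(1-\mathcal F)E^{1/2}R_n}^2+o(1)$ by \eqref{e:kato}. Letting $\mathcal F\uparrow1$ shows that $Q$ is a minimizer.

For an admissible finite rank perturbation $B$ with range in $H^{1/2}$,
\begin{equation}\label{e:expand}
0\le\E_Z(Q+B)-\E_Z(Q)=\tr HB+\tfrac12\mathcal C(\rho_B)-\tfrac12\Ex(B).
\end{equation}
Finite rank rotations of $\gamma_-$ show that it commutes with $H$. The choice $B=\pm\eps|\gamma_\pm f\rangle\langle\gamma_\pm f|$ gives $\pm H\gamma_\pm\ge0$. The last two terms of \eqref{e:expand} cancel if $B$ has rank one. For $B=|f\rangle\langle f|-|h\rangle\langle h|$ their sum is
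\begin{equation}\label{e:pair}
-\tfrac12\iint w(x-y)\,|f(x)\otimes h(y)-h(x)\otimes f(y)|^2 .
\end{equation}
As in \cite{Lieb81}, it follows that $\gamma_-$ has at most one fractionally occupied orbital. This orbital lies in $\ker H$, so filling it produces a ground state.

For \eqref{e:global}, take $k=CZ^{1/2}$ and $B=ck^{-1}\sqrt\nu\,P_+\mathbf 1(k\le|p|\le2k)$, with $c$ chosen so that $BB^*$ has density $\nu$. For large $C$ we have $\|B\|\le1$, so $Q'=P_+BB^*P_+$ is admissible, and $T(Q')\lesssim Z^{3/2}$. Moreover $\hs{P_-B}\lesssim\|\nabla\sqrt\nu\|/k\lesssim1$. Thus $\rho_{Q'}-\nu$ is $O(Z^{1/2})$ in $L^1$, and it is $O(Z)$ in $L^{3/2}$ by \eqref{e:LT}. The Hardy-Littlewood-Sobolev inequality gives $\mathcal C(\nu-\rho_{Q'})\lesssim\|\nu-\rho_{Q'}\|_{L^{4/3}}^2\lesssim Z^{7/4}$.
\end{proof}

\subsection{Orbitals near the Fermi level}
From now on $Q$ is a ground state.

\begin{lemma}[Coulomb gap]\label{l:gap}
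For $r\ge1$ and $\lambda>0$ there is a sign $\sigma$ such that $\|f\|_{L^2(B_r)}\lesssim(r\lambda)^{1/4}\|f\|$ on a subspace of codimension at most one in $\Ran\gamma_\sigma\mathbf 1(|H|\le\lambda)$.
\end{lemma}

\begin{proof}
Suppose that for both signs this range contains a two-dimensional space on which $\|f\|_{L^2(B_r)}\ge a\|f\|$. Choose unit vectors $f$ and $h$ in the spaces for $+$ and $-$ that are orthogonal in $L^2(B_r)$. Restricting \eqref{e:pair} to $B_r\times B_r$, we get $0\le2\lambda-ca^4/r$ from \eqref{e:expand}. The min-max principle concludes the proof.
\end{proof}

The next bound is obtained by averaging over $Z$, by analogy with the Wegner estimate for random operators. It is needed only for Theorem \ref{t:main}.

\begin{lemma}\label{l:wegner}
There is a set $\mathcal N$ of finite measure such that for $Z\notin\mathcal N$, $r\ge1$ and $f\in H^1$,
\[
\|f\|_{L^2(B_r)}^4\lesssim Z^2r^2\|Hf\|\,\|f\|^3 .
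\]
\end{lemma}

\begin{proof}
Let $I(Z)=\min\E_Z$. The function $\frac12Z^2\mathcal C(\nu_1)-I(Z)$ is convex and lies between $0$ and $CZ^2$. Its second derivative therefore has mass $O(2^n)$ on $[2^{n-1},2^{n+2}]$. By the weak type maximal inequality, outside a subset of $[2^n,2^{n+1}]$ of measure $O(2^{-n})$, the function $I$ is differentiable and
\[
I(Z+s)\ge I(Z)+sI'(Z)-Z^2s^2\qquad(|s|\le1).
\]
For such $Z$ we have $I'(Z)=\langle\nu_1,\varphi\rangle$. For a unit vector $f\in H^1\cap\Ran\gamma_\pm$, use $Q\pm|f\rangle\langle f|$ as a trial state for $I(Z+s)$. This gives
\[
\langle f,|H|f\rangle\ge\pm s\langle f,(w*\nu_1)f\rangle-CZ^2s^2 .
\]
Optimize in $s$ and use $w*\nu_1\gtrsim1/r$ on $B_r$. A general $f$ is the sum of $\gamma_+f$ and $\gamma_-f$.
\end{proof}

\section{Decay and positivity}\label{s:apriori}

\subsection{Local quantities}
Put $L=\log Z$, $t=\log(r/R_*)$ and
\[
r_j=R_*e^j,\qquad v_j=v(1/r_j),\qquad\mu_j=v_j/r_j,\qquad A_j=\{r_{j-1}<|x|<r_{j+1}\}\qquad(j\in\mathbb Z).
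\]
Then $Z/r_j=L^2e^{-j}$, and $v_j\sim L+j$ for $j\ge0$. A {\em cutoff at scale $j$} is a real function $\zeta$ such that $\zeta(r_j\,\cdot)$ belongs to a fixed bounded subset of $C_c^\infty(\R^2\setminus\{0\})$. Fix radial cutoffs $\psi_j$ supported in $A_j$ with $\sum\psi_j^2=1$. For a sequence $a_j$ we write $\tilde a_j=\max_{|i-j|\le C}a_i$, with a fixed, sufficiently large $C$.

Let $\Lambda_j=(1+E/\mu_j)^{1/2}$. After rescaling $r_j$ to $1$, the symbol bounds \eqref{e:vest} imply the following facts for $\zeta\in C_c^\infty(\R^2)$, uniformly in $j$.
\begin{itemize}
\item[(a)] We have $\langle p\rangle^{1/3}\lesssim\Lambda_j\lesssim\langle p\rangle^{1/2}$, the operator $\Lambda_j\zeta\Lambda_j^{-1}$ is bounded, and $\|[E,\zeta]\|+\|[\D,\zeta]\|\lesssim\mu_j$.
\item[(b)] The commutator $[S,\zeta]$ maps $H^s$ to $H^{s+1}$.
\item[(c)] If $\zeta'\in C_c^\infty$ equals $1$ near the support of $\zeta$, then $\zeta S(1-\zeta')$ and $\mu_j^{-1}\zeta E(1-\zeta')$ are {\em smoothing}. This means that they are trace class from $H^{-n}$ to $H^n$ for all $n$.
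\end{itemize}
Define the local kinetic energy $e_j$ and the local Fermi momentum $K_j\ge1$, both dimensionless, by
\[
e_j=1+\hs{\Lambda_j\psi_jQ}^2,\qquad K_j^2E(K_j/r_j)=\mu_je_j .
\]
By \eqref{e:vest},
\begin{equation}\label{e:K}
K_j^{8/3}\lesssim e_j\le K_j^3\lesssim v_je_j,\qquad\text{and}\qquad K_j^3\sim e_j\ \text{ if }K_j\le r_j^{1/2}.
\end{equation}
For any cutoff $\zeta$ at scale $j$ we have
\begin{equation}\label{e:loc}
\hs{\Lambda_j\zeta P_\pm Q}^2\lesssim\tilde e_j,\qquad\hs{\zeta P_\pm Q}\lesssim\tilde K_j,\qquad r_j\Ex(\zeta Q)\lesssim v_j\tilde e_j .
\end{equation}
Indeed, (a) and (c) reduce these bounds to the corresponding ones for $\psi_iQ$. The second then follows by splitting momenta at $K_i/r_i$, and the third from \eqref{e:kato}.

In polar coordinates on $\R^3_+$ write $rU=u(t)+u^\perp(t,\vartheta)$, where $u^\perp$ has mean zero on the hemisphere $\mathbb S^2_+$. Set $u_j=u(j)$ and
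\begin{gather*}
D_j=\int_{j-1}^{j+1}\Big(u'^2+\int_{\mathbb S^2_+}|\nabla_{t,\vartheta}u^\perp|^2\Big)dt+r_j\int_{A_j}|\nabla\varphi|^2,\\
s_j=v_je_j+D_j,\qquad b_j^2=u_j^2+s_j .
\end{gather*}
The trace inequality gives
\begin{equation}\label{e:trace}
\big\|\varphi-u_j/|x|\big\|_{L^2(A_j)}+r_j^{1/2}\big\|\varphi-u_j/|x|\big\|_{L^4(A_j)}\lesssim D_j^{1/2}.
\end{equation}
By (a), \eqref{e:global} and Hardy's inequality, $b_j^2\lesssim Z^{7/4}r_j$ whenever $r_j\gtrsim1$.

In the following trace computations, the operators paired with $Q$ are first multiplied on both sides by an even mollifier $J_n$, and then $n\to\infty$. The mollifier commutes with $S$ and $E$. Since $\nabla\varphi\in L^2$, the commutator $[\varphi,J_n]$ tends weakly to zero in the Hilbert-Schmidt class, so it does not contribute in the limit. We omit $J_n$ from the notation. We write $f_o=\frac12[f,S]S$ for the part of $f$ that anticommutes with $S$.

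\begin{lemma}\label{l:dens}
If $f\in H^1$ has compact support and $\nabla f$ is supported in $\{|x|\sim r_j\}$, then $|\langle\rho^o,f\rangle|\lesssim\tilde e_j^{1/2}\|\nabla f\|$. If $f$ itself is supported there, then $|\langle\rho,f\rangle|\lesssim\tilde K_j^2(\|f\|_{L^\infty}+\|\nabla f\|)$.
\end{lemma}

\begin{proof}
Rescale $r_j$ to $1$ and take a cutoff $\zeta$ equal to $1$ near the annulus. We have $\langle\rho^o,f\rangle=\frac12\tr([f,S]SQ)$. By (c), the trace norm of $[f,S](1-\zeta)$ is $O(\|\nabla f\|)$. In Fourier space, $\hs{[f,S]\langle p\rangle^{-1/3}}\lesssim\|f\|_{H^1}$. The first claim now follows from \eqref{e:loc}. For the second, add the bound $\int\zeta^2|\rho^\pm|=\hs{\zeta P_\pm Q}^2\lesssim\tilde K_j^2$.
\end{proof}

The next lemma says that a large potential must create particles.

\begin{lemma}\label{l:pot}
For a cutoff $\zeta$ at scale $j$,
\[
r_j^{-1}\Big|\int\zeta^2\varphi\Big|\lesssim m_j:=v_j\tilde K_j+(v_j\tilde K_j\tilde b_j)^{1/2}.
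\]
Consequently $\tilde b_j\lesssim v_j\tilde K_j+\tilde s_j^{1/2}$.
\end{lemma}

\begin{proof}
We drop the index $j$. For $k\ge\tilde K$ let $B=\zeta P_+\mathbf 1(k\le r|p|\le2k)$. Then $\hs B\lesssim k$ and $\hs{P_-B}\lesssim1$, so $\hs{\gamma_-B}\lesssim\tilde K$. By \eqref{e:kato}, \eqref{e:loc} and \eqref{e:trace},
\[
r\hs{\D B}\lesssim vk^2,\qquad r\hs{XB}\lesssim(v\tilde ek)^{1/2}\lesssim vk^2,\qquad r\hs{\varphi B}\lesssim\tilde bk .
\]
Since $H\gamma_+\ge0$, we have $-\tr B^*HB\le\hs{HB}\hs{\gamma_-B}$. Also $\tr B^*\varphi B=ck^2r^{-2}\int\zeta^2\varphi$. Hence $r^{-1}\int\zeta^2\varphi\lesssim vk+\tilde b\tilde K/k$, and we choose $k=m/v$. The opposite bound follows by using $P_-$ in place of $P_+$. The last assertion follows from \eqref{e:trace} and Young's inequality.
\end{proof}

\begin{lemma}[Local energy inequality]\label{l:cacc}
For every $\eps>0$ there is $C_\eps$ such that, for $r_j\ge C_\eps$ and any cutoff $\zeta$ at scale $j$,
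\[
(1-\alpha_0)\,r_j\hs{E^{1/2}\zeta Q}^2\le r_j\langle\rho,\zeta^2\varphi\rangle+\eps\tilde s_j+C_\eps v_j .
\]
\end{lemma}

\begin{proof}
We drop the index $j$. Take a cutoff $\zeta'$ equal to $1$ near the support of $\zeta$, and let $\Omega_\pm=\zeta'P_\pm\zeta^2P_\pm\zeta'\ge0$. By Proposition \ref{p:exist},
\[
0\ge\tr H(\Omega_+\gamma_--\Omega_-\gamma_+)=\Re\tr H\Omega Q+\Re\tr HN,
\]
where $\Omega=\Omega_++\Omega_-=\zeta^2-\zeta'(\zeta^2)_o\zeta'$ and $N=\Omega_+P_--\Omega_-P_+$. Since $\zeta^2P_\pm\zeta'P_\mp=-\zeta^2P_\pm(1-\zeta')P_\mp$, the operator $N$ is $\zeta'$ times a smoothing operator. Therefore $r|\tr HN|\lesssim v+\tilde b$.

The operator $\Omega$ differs from $\zeta^2-(\zeta^2)_o$, which commutes with $S$, by a smoothing operator. The part of $Q$ that commutes with $S$ is $SQ^2$. Hence, by (a), (c) and \eqref{e:loc},
\[
\Re\tr\D\Omega Q=\Re\tr QE\zeta^2Q+O(\mu)=\hs{E^{1/2}\zeta Q}^2+O(\mu\tilde K^2).
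\]
After rescaling, $(\zeta^2)_o\Lambda^{-1}$ maps $L^2$ to $H^{4/3}$. Thus $\hs{\varphi\zeta'(\zeta^2)_o\Lambda^{-1}}\lesssim\tilde b/r$, and
\[
\Re\tr\varphi\,\Omega Q=\langle\rho,\zeta^2\varphi\rangle+O(\tilde b\,\tilde e^{1/2}/r).
\]
Finally, \eqref{e:kato} and (b) give
\[
\Re\tr X\Omega Q\le\Ex(\zeta Q)+\Ex(\zeta'Q)^{1/2}\Ex\big((\zeta^2)_o\zeta'Q\big)^{1/2}\le\alpha_0\hs{E^{1/2}\zeta Q}^2+C(v\tilde s)^{1/2}\tilde K/r .
\]
By Lemma \ref{l:pot}, the total error multiplied by $r$ is at most $C(v\tilde K^2+(v\tilde s)^{1/2}\tilde K+v^{-1/2}\tilde s)$. It remains to use $K^2\lesssim e^{3/4}$ and the fact that $v_j\to\infty$ as $r_j\to\infty$.
\end{proof}

\subsection{Weighted estimates}
Let $j_0$ be such that $r_{j_0}$ is comparable to a large constant. Consider smooth radial weights $\omega=r\theta(t)$ that are constant for $t\le j_0+C$ and for large $t$. We require that
\[
-1\le\theta'/\theta\le9/5,
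\]
and that the higher derivatives of $\log\theta$ are bounded by fixed constants. Put $\theta_j=\theta(j)$ and $\varpi=\theta+\theta'$. Apply Lemma \ref{l:cacc} with $\zeta_j=(\omega/\omega(r_j))^{1/2}\psi_j$, multiply by $\theta_j$, sum, and use \eqref{e:poisson}. This gives
\begin{equation}\label{e:sum}
c\sum_{j\ge j_0}\theta_jv_je_j+I_\omega\le C\omega(0)Z^{7/4}+\sum_{j\ge j_0}\theta_j\big(\eps s_j+C_\eps v_j+C\Sigma_j\big),
\end{equation}
where
\[
I_\omega=\int_{\R^3_+}\nabla U\cdot\nabla(\omega U)+\int_{\R^2}\nabla\varphi\cdot\nabla(\omega\varphi),\qquad\Sigma_j=r_j|\langle\nu,\zeta_j^2\varphi\rangle|\lesssim\frac Z{r_j}\min(m_j,b_j).
\]
The region $r\lesssim r_{j_0}$ was estimated by \eqref{e:global}. The sums converge: since $s_j/r_j$ is bounded, one can first absorb the term $\eps s_j$ in truncated sums.

We need two lower bounds for $I_\omega$. Let $\bar V$ denote the mean of a function $V$ over the equator of $\mathbb S^2_+$. If $\bar V=0$, or if $V$ has mean zero on $\mathbb S^2_+$, then $\int|\nabla_\vartheta V|^2\ge2\int V^2$. For general $V$ it follows that $\int|\nabla_\vartheta V|^2\ge1.99\int V^2-C\bar V^2$. Now $a=r\omega'/\omega$ lies in $[0,14/5]$, so $a^2/4\le1.96$. On every hemisphere we therefore have
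\begin{equation}\label{e:coerc}
\int_{\mathbb S^2_+}\nabla V\cdot\nabla(\omega V)\ge c\,\omega\int_{\mathbb S^2_+}\Big(|\nabla V|^2+\frac{V^2}{r^2}\Big)-C\omega\frac{\bar V^2}{r^2}.
\end{equation}
The last term can be dropped if $V$ has mean zero. The planar integral in $I_\omega$ is at least $\frac12\int\omega|\nabla\varphi|^2-C\sum\theta_jb_j^2/r_j$. By compactness of the trace and Lemma \ref{l:pot}, $\int_j^{j+1}(r\bar U)^2dt\le\eps\tilde b_j^2+C_\eps m_j^2$. Taking $V=U$ in \eqref{e:coerc}, we get from \eqref{e:sum} that
\begin{equation}\label{e:W1}
\sum_{j\ge j_0}\theta_jb_j^2\lesssim\omega(0)Z^{7/4}+\sum_{j\ge j_0}\theta_j\Big(m_j^2+\frac Z{r_j}m_j\Big).
\end{equation}
Alternatively, take $V=u^\perp/r$. The radial part of $U$ contributes exactly $2\pi\int(u'-u)(\theta u)'dt=2\pi\int(\theta u'^2-\frac12\varpi'u^2)dt$. Thus
\begin{equation}\label{e:W2}
I_\omega\ge c\sum_{j\ge j_0}\theta_jD_j-\pi\int\varpi'u^2dt-C\sum_{j\ge j_0}\theta_jb_j^2/r_j .
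\end{equation}

\begin{proposition}\label{p:B}
For $r_j\gtrsim1$ and any weight as above,
\begin{equation}\label{e:B}
b_j^2+\Sigma_j\mathbf 1_{j\ge j_0}\lesssim v_j^4+L^4e^{-12j/7}+Z^{-1/100}e^{-9j/5}.
\end{equation}
Moreover, $K_j^3\sim e_j$ for $r_j\gtrsim Z^{3/5}$.
\end{proposition}

\begin{proof}
By \eqref{e:K}, $(v_jK_j)^3\lesssim\ell_jb_j^2$ with $\ell_j=v_j^3$, and one may take $\ell_j=v_j^2$ if $K_j\le r_j^{1/2}$. Young's inequality gives
\begin{equation}\label{e:young}
m_j^2+(Z/r_j)m_j\le\eps\tilde b_j^2+C_\eps\big(\tilde\ell_j^2+\tilde\ell_j^{2/7}(Z/r_j)^{12/7}\big).
\end{equation}
Use \eqref{e:W1} with $\theta_j\sim\min(e^{9(j-i)/5},e^{i-j})$, so that $\omega(0)\sim r_i^{-9/5}$. Since $12/7<9/5$, the choice $\ell_j=v_j^3$ yields
\[
b_i^2\lesssim Z^{7/4}r_i^{-9/5}+v_i^6(1+Z/r_i)^{12/7}.
\]
For $r_i\gtrsim Z^{3/5}$ this gives $K_i^3\lesssim b_i^2=o(r_i^{3/2})$, which proves the last assertion.

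Now repeat the argument with $\ell_j=v_j^2$ in that range. These indices produce the first two terms of \eqref{e:B}. The other indices and the term with $\omega(0)$ contribute at most $CZ^{1.78}r_i^{-9/5}\lesssim Z^{-1/100}e^{-9i/5}$. The bound for $\Sigma_j$ then follows from \eqref{e:young}.
\end{proof}

\subsection{Decay estimate}
Testing \eqref{e:poisson} with $f_r=\min(1,r/|x|)$ gives Newton's formula
\begin{equation}\label{e:newton}
u(t)=\langle\nu-\rho,f_r\rangle+O(1)\qquad(t\ge0).
\end{equation}
Here the planar integral was bounded by \eqref{e:B}. The difference of two functions $f_r$ vanishes inside the smaller radius. Lemma \ref{l:dens} therefore gives, for $i\ge0$,
\begin{equation}\label{e:osc}
\osc_{[i,i+1]}u\lesssim L^2e^{-i}+\mathcal K_i,\qquad u_{i+1}-u_i\ge cL^2e^{-i}-C\mathcal K_i,\qquad\mathcal K_i:=\sum_{n\ge i-C}e^{i-n}K_n^2 .
\end{equation}
Let $\varsigma=11/20$ and define the envelope
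\[
u_i^*=\max\Big\{v_i,\ L^2e^{-\varsigma i},\ \sup_{0\le t\le i}e^{-\varsigma(i-t)}|u(t)|\Big\}.
\]

\begin{proposition}\label{p:decay}
For $i\ge C$ we have $u_i^*\lesssim v_i+L^2/i$ and
\begin{equation}\label{e:P}
v_i\mathcal K_i^{3/2}\lesssim\sum_{n\ge i-C}e^{i-n}s_n\lesssim(u_i^*)^3v_i^{-2}+L^2e^{-i}u_i^* .
\end{equation}
In particular, for every $\delta>0$ and $r_j\ge Z^{1+\delta}$, with constants depending on $\delta$,
\begin{equation}\label{e:ext}
|u_j|+s_j\lesssim v_j,\qquad e_j\lesssim1,\qquad\osc_{[j,j+1]}u\lesssim1,\qquad\sup_{r_j\le r\le r_{j+1}}|\Ze(r)-u_j|\lesssim1 .
\end{equation}
\end{proposition}

\begin{proof}
We use weights with $\theta=e^{9t/5}$ on $[j_0+C+1,0]$. By \eqref{e:B}, the indices $j\le C$ contribute $O(L^4)$ to \eqref{e:sum} and \eqref{e:W2}. For $j\ge0$ we have $b_j^2/r_j\lesssim1$ and $\Sigma_j\le CL^2e^{-j}|u_j|+\eps s_j+C_\eps L^4e^{-2j}$. Hence
\begin{equation}\label{e:W3}
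c\sum_{j\ge0}\theta_js_j\le\int_0^\infty\varpi'u^2dt+CL^4+C\sum_{j\ge0}\theta_j\big(v_j+L^2e^{-j}|u_j|\big).
\end{equation}

Fix a large constant $T_0$ and put $\eta=1/(T_0+t)$. First let $\varpi$ be proportional to $(1+t/T_0)^3$ on $[1,i]$, and cut it off to zero on $[i,i+1]$. We can arrange that $\varpi'\lesssim\eta\theta$ on $[1,\infty)$ and that $\varpi'\le-c\theta$ on the middle half of $[i,i+1]$. By Lemma \ref{l:pot} and $vK^3\lesssim s$,
\[
\eta u^2\lesssim\eta v^2\tilde K^2+\eta\tilde s\le\eps\tilde s+C_\eps\eta^3v^4 .
\]
Since $\theta\eta^3\lesssim1$ and $\theta_i\sim i^3$, the bounds \eqref{e:W3} and \eqref{e:B} give $s_i+u_i^2\lesssim v_i^4i^{-2}+iv_i$. As $v_i\sim L+i$, this proves the bound on $u_i^*$.

Next let $\theta=e^{9t/5}$ on $[0,i-1]$ and $\varpi=0$ on $[i,\infty)$. Since $\int_0^\infty\varpi'<0$, \eqref{e:osc} gives
\[
\int_0^\infty\varpi'u^2\le\int_0^i\varpi'(u^2-u_i^2)\lesssim\sum_{0\le j<i}\theta_ju^*_{j+1}\osc_{[j,j+1]}u\lesssim\theta_iL^2e^{-i}u_i^*+\sum_{n\ge-C}\theta_ne^{\varsigma(i-n)_+}u_i^*K_n^2 .
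\]
Apply $aK_n^2\le\eps s_n+C_\eps a^3v_n^{-2}$ to the last sum. In the last sum of \eqref{e:W3}, use $|u_j|\lesssim|u_i|+\sum_{n=i}^js_n^{1/2}$ for $j>i$, and absorb the square roots as before. All the geometric sums converge, because $3\varsigma<9/5$ and $1+\varsigma<9/5$. Also $L^4\lesssim\theta_i(u_i^*)^3v_i^{-2}$. This proves the second inequality in \eqref{e:P}, and the first is H\"older's inequality.

Finally, \eqref{e:ext} follows from these bounds, \eqref{e:newton}, \eqref{e:osc} and Lemma \ref{l:dens}.
\end{proof}

\subsection{Positivity}
We must exclude that the net charge disappears already near $R_*$. The quantum problem has no maximum principle, but its limit at this scale does.

\begin{proposition}\label{p:lower}
Every sequence of ground states with $Z\to\infty$ has a subsequence along which, for some $c>0$, we have $u_j\ge cL^2/j$ whenever $1/c\le j\le cL$.
\end{proposition}

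\begin{proof}
{\em Step 1: the limit problem.} Let $U_Z=R_*L^{-2}U(R_*\cdot)$, with trace $\varphi_Z$, and let $\rho_Z=R_*^2L^{-2}\rho(R_*\cdot)$. For fixed $j$, \eqref{e:B} gives $b_j\lesssim L^2$ and $e_j\lesssim L^3$. Along a subsequence, $U_Z\rightharpoonup U_\infty$ in $H^1$ on compact sets avoiding the origin.

The densities converge in $\mathcal D'(\R^2\setminus\{0\})$ to some $\rho_\infty\in L^{3/2}_{\rm loc}$. Indeed, $\rho^o$ disappears by Lemma \ref{l:dens}. For $\rho^\pm$, split $\psi_jP_\pm Q$ at $|p|=r_j^{-1/2}$. The high part tends to zero in the Hilbert-Schmidt norm. On the low part $v(|p|)\gtrsim v_j$, so \eqref{e:LT} bounds its rescaled density in $L^{3/2}$.

The planar term in \eqref{e:poisson} acquires a factor $1/R_*$. Thus $U_\infty$ is harmonic, and away from the origin
\[
-\partial_3U_\infty=d|x|^{-3}-2\pi\rho_\infty\quad\text{on }\R^2 .
\]
Lemma \ref{l:cacc} gives $\liminf\langle\rho_Z,\zeta^2\varphi_Z\rangle\ge0$ for $\zeta\in C_c^\infty(\R^2\setminus\{0\})$. By \eqref{e:poisson} and lower semicontinuity of the Dirichlet integral, $\limsup\langle\rho_Z,\zeta^2\varphi_Z\rangle\le\int\zeta^2\rho_\infty U_\infty$. Hence $\rho_\infty U_\infty\ge0$ almost everywhere on $\R^2$.

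{\em Step 2: $U_\infty\ge0$.} Let $V=\max(-U_\infty,0)$. Where $V>0$ on the plane we have $-\partial_3U_\infty\ge d|x|^{-3}$. The even extension of $V$ is therefore subharmonic away from the origin, and \eqref{e:B} gives $V\lesssim r^{-1}+r^{-13/7}$. Test the equation with $\omega V$, where $\omega=\min(r,\eps)^{14/5}$. This is allowed by \eqref{e:B}, because $12/7<9/5$. Using \eqref{e:coerc} for $r<\eps$, we find
\[
c\int\omega|\nabla V|^2+c\int_0^\infty\omega\bar Vr^{-2}dr\le C\int_0^\eps\omega\bar V^2dr .
\]
Since $\bar V\lesssim r^{-13/7}$ near the origin, the right side is absorbed for small $\eps$. Hence $V=0$.

{\em Step 3: a starting point.} The functions $u/L^2$ converge locally uniformly to some $y\ge0$, and $y(t)\to0$ as $t\to\infty$ by Proposition \ref{p:decay}. Suppose that $e^{\varsigma t}y(t)$ is bounded for $t\ge0$. Then \eqref{e:P} gives $\limsup_Z\mathcal K_i/L^2\lesssim e^{-31i/30}$. By \eqref{e:osc}, $y(i+1)>y(i)$ for all large $i$, which is impossible. Thus there are arbitrarily large $T$ with $e^{\varsigma T}y(T)=\max_{[0,T]}e^{\varsigma t}y>1$.

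By \eqref{e:osc} and Proposition \ref{p:decay}, for any $\eps>0$ and all large $i$ and $Z$,
\begin{equation}\label{e:step}
\osc_{[i,i+1]}u\le C(u_i^*/v_i)^2+Ce^{-(1-\varsigma)i}u_i^*\le\eps u_i^* .
\end{equation}
Fix a large $T$ as above. Since $e^{-\varsigma}>1/2$, for $i=\lfloor T\rfloor$ and large $Z$ we get $u_i\ge u_i^*/2\ge cL^2$.

{\em Step 4: propagation.} If $u_i\ge u_i^*/2$ and $u_i\ge3v_i$, then \eqref{e:step} gives
\[
u_{i+1}^*\le\max\{e^{-\varsigma}u_i^*,\ u_{i+1}+\eps u_i^*,\ v_{i+1}\}\le2u_{i+1}.
\]
So, as long as $u_i\ge3v_i$, we may replace $u_i^*$ by $2u_i$ in \eqref{e:step}. This yields
\[
L^2/u_{i+1}\le(1+Ce^{-(1-\varsigma)i})\,L^2/u_i+C .
\]
Hence $L^2/u_i\lesssim i$, which keeps $u_i\ge3v_i$ for $i\le cL$.
\end{proof}

\section{Counting the screening electrons}\label{s:count}

Fix a small $\delta>0$, on which constants may now depend. The radii $R,R_1,R_2$ belong to the sequence $(r_j)$ and are at least $Z^{1+\delta}$. Put
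\[
\Pi_R=\mathbf 1(|p|>1/R),\qquad\lo_R=1-\Pi_R,\qquad\mu_R=E(1/R),\qquad[f]_R=\|(R|p|)^{1/2}\lo_Rf\| .
\]
Note that $\mu_R[f]_R^2\le\|E^{1/2}\lo_Rf\|^2$. For $R_1\le R_2$ we call $\Pi=\Pi_{R_2}\lo_{R_1}$ a {\em window}, and $\ell=\log(R_2/R_1)$ its length. An inequality holds {\em mod $k$} if it holds on a subspace of codimension at most $k$.

\subsection{The Fock operator at low momenta}
Write $W=\sum W_j$, where $W_j$ is the part of the kernel with $r_j\le\max(|x|,|y|)<r_{j+1}$. We start from $r_j\in[1,e)$ and include the central region in the first term. By \eqref{e:B} and \eqref{e:ext}, $b_j\lesssim v_j+Z^{1+\delta/2}/r_j$. For $1/2\le a<1$ we claim that
\begin{equation}\label{e:Wj}
\|W_jf\|\lesssim\tilde b_j\|f\|_{L^\infty(B_{r_{j+1}})},\qquad\|W_jf\|\lesssim\tilde b_j\,r_j^{a-1}\||p|^af\| .
\end{equation}
For $\varphi$ this follows from \eqref{e:trace} and the embedding $\dot H^a\subset L^{2/(1-a)}$. For the exchange part $X_j$, the Cauchy-Schwarz inequality and \eqref{e:loc} give
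\[
\|X_jf\|^2\lesssim\frac{\tilde s_j}{r_j}\,\sup_x\int_{B_{r_{j+1}}}\frac{|f(y)|^2}{|x-y|}dy .
\]
One then uses H\"older's inequality, or Kato's if $a=1/2$. For the central term, \eqref{e:global} gives the same bounds with $Z^{7/8}$ in place of $\tilde b_j$.

\begin{lemma}\label{l:low}
Let $0<a<1$ and $f\in\Ran\lo_R$. Then $\|Wf\|+\|Hf\|\lesssim\mu_R\|(R|p|)^af\|$ mod $2g$. For every $\eps>0$ we also have $\|Wf\|\le\eps\mu_R\|(R|p|)^af\|$ mod $C_\eps$.
\end{lemma}

\begin{proof}
We may assume that $a\ge1/2$ and $\|(R|p|)^af\|=1$. Then $\|\D f\|\lesssim\mu_R$. Impose the $2g$ conditions $f(0)=0$, so that $|f(x)|\lesssim|x|/R^2$. By \eqref{e:Wj}, for $M\ge1$,
\[
\sum_{r_j\le R/M}\|W_jf\|\lesssim\mu_R(M^{-1}+Z^{-\delta/2}),\qquad\sum_{r_j\ge MR}\|W_jf\|\lesssim\mu_RM^{(a-1)/2}.
\]
The case $M=1$ proves the first claim. For the remaining $j$, the operator $W_j(R|p|)^{-a}\lo_R$ has Hilbert-Schmidt norm at most $C_M\mu_R$, by \eqref{e:trace} and \eqref{e:kato}. This proves the second claim.
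\end{proof}

For a window $\Pi$ and $0<a<1$, define
\[
M_a=\Pi E^{a-1}WE^{-a}\Pi,\qquad M_a^0=\Pi|p|^{a-1}|x|^{-1}|p|^{-a}\Pi,\qquad\beta_j=u_j/v_j .
\]
By \eqref{e:ext}, the numbers $\beta_j$ are bounded and $|\beta_{j+1}-\beta_j|\lesssim1/L$.

\begin{lemma}\label{l:frozen}
For every $\beta\in\R$ we have $\|M_a-\beta M_a^0\|\le C_a\big(\max_{R_1\le r_j\le R_2}|\beta_j-\beta|+L^{-1/2}\big)$.
\end{lemma}

\begin{proof}
Let $\Delta_j=\Pi_{r_{j+1}}\lo_{r_j}$. For $i\le j$ in the window we claim that
\begin{equation}\label{e:block}
\|\Delta_i(W-u_j/|x|)\Delta_j\|\lesssim(1+j-i)^2v_j^{1/2}/r_j .
\end{equation}
If $r_n\ge Z^{1+\delta/4}$, then by \eqref{e:trace} and \eqref{e:ext} the $n$-th part of $W-u_j/|x|$ satisfies \eqref{e:Wj} with $\tilde b_n$ replaced by $c_n=v_n^{1/2}+|n-j|$. A unit vector in $\Ran\Delta_j$ is bounded pointwise by $C/r_j$. Hence this part contributes at most $Cc_n/r_j$ times
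\[
r_n/r_i\quad(n\le i),\qquad1\quad(i<n\le j),\qquad(r_j/r_n)^{1/2}\quad(n>j).
\]
In the same way, the region $r\le Z^{1+\delta/4}$ contributes at most $C(LZ^{1+\delta/2}+v_jZ^{1+\delta/4})/(r_ir_j)$. This proves \eqref{e:block}. Likewise $\|\Delta_i|x|^{-1}\Delta_j\|\lesssim(1+j-i)/r_j$.

The ratio of any two values of $v$ on these two momentum shells is $1+O((1+j-i)/L)$. The $(i,j)$ and $(j,i)$ blocks of $M_a-\beta M_a^0$ are therefore bounded by the asserted quantity times $(1+j-i)^Ce^{-\min(a,1-a)(j-i)}$. Schur's test finishes the proof.
\end{proof}

\subsection{The index and its asymptotics}
For projections with compact difference let
\[
\ind(P,P')=\dim(\Ran P\cap\ker P')-\dim(\ker P\cap\Ran P').
\]
This index is additive \cite{ASS}. If $P-P'$ is Hilbert-Schmidt, the index is the sum of the traces of its two diagonal blocks with respect to $P'$ \cite{HLSe}.

Consider $\mathcal A=\D+Y+W'$ on $\Ran\Pi_R$ or on a window. Here $Y$ is a bounded function of $|p|$ with $|Y|\le E/2$, and $W'$ is symmetric with $W'\langle p\rangle^{-1/4}$ compact. Integrating the resolvent identity along the imaginary axis shows that $\mathbf 1(\mathcal A<0)-P_-$ is compact and maps $L^2$ to $H^{1/2}$. We set
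\[
n(\mathcal A)=\ind\big(\mathbf 1(\mathcal A<0),P_-\big).
\]
By additivity, if $\mathcal A\le\mathcal A'$ mod $k$, then $n(\mathcal A')\le n(\mathcal A)+k$. On a window the same definition applies with $S$ in place of $\D$. There $n(E^{-s}\mathcal AE^{-s})$ does not depend on $s$, since the dimension of the kernel does not.

\begin{lemma}\label{l:szego}
\begin{itemize}
\item[$i)$] For $\beta>0$, the quantity $|\ell^{-1}n(S+\eps-\beta M^0_{1/2})-gF(\beta)|$ tends to zero if first $\ell\to\infty$ and then $\eps\to0$.
\item[$ii)$] For $0<a<1$, $A>1$ and $\eps>0$ there is $c>0$ such that, on every window with $R_2\le Z^A$, we have $\|(S-M_a)f\|\ge c\|f\|$ mod $\eps L$.
\end{itemize}
\end{lemma}

\begin{proof}
In the variable $\log|p|$, the operator $M_a^0$ is a convolution truncated to an interval of length $\ell$. Its symbol is computed in \cite[Section 2]{MoMu}. In the channel of total angular momentum $J\in\mathbb Z+\frac12$, which has multiplicity $g$, the operator $S$ interchanges the two components. The symbol of $M^0_a$ is $\operatorname{diag}(k_{|J-1/2|},k_{|J+1/2|})$, where
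\[
k_m=\frac12\prod_\pm\frac{\Gamma\big((m+\frac12\pm z)/2\big)}{\Gamma\big((m+\frac32\pm z)/2\big)},\qquad z=a-\tfrac12+is,\quad s\in\R .
\]
The product of its two entries is $(J^2-z^2)^{-1}$. The symbol is continuous and tends to zero as $|J|+|s|\to\infty$, so only finitely many channels matter.

We use Szeg\H o's first limit theorem for matrix symbols \cite{BS}, in the following form. Take a self-adjoint operator built from such truncated convolutions and constant matrices by sums, products and continuous functions. Take an interval at positive distance from the spectrum of its symbol at $s=\infty$, whose endpoints are eigenvalues of the symbol only on a null set. Then the number of eigenvalues in that interval is $\frac\ell{2\pi}\int N(s)\,ds+o(\ell)$, where $N(s)$ is the same count for the symbol.

By the Birman-Schwinger principle, the index in $i)$ is the number of eigenvalues above $1$ of $\beta(M^0_{1/2})^{1/2}(S+\eps)^{-1}(M^0_{1/2})^{1/2}$. Setting $\eps=0$ changes this operator by $O(\eps)$ in norm. Its symbol then has eigenvalues $\pm\beta(J^2+s^2)^{-1/2}$. This proves $i)$, since
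\[
\frac1{2\pi}\sum_J\big|\{s:J^2+s^2<\beta^2\}\big|=F(\beta).
\]

The symbol of $S-\beta M_a^0$ is singular only where $J^2-z^2=\beta^2$, which is a finite set. Apply the theorem to $|S-\beta M_a^0|^2$. For every $\eps'>0$ we get $\|(S-\beta M_a^0)f\|\ge3c\|f\|$ mod $\eps'\ell+C$. By compactness, $c$ and $C$ can be chosen uniformly for bounded $\beta$. Now divide the window into a bounded number of windows, on each of which $\|M_a-\beta M_a^0\|\le c$ for some $\beta$; this is possible by Lemma \ref{l:frozen}. By Lemma \ref{l:low} with exponents $a$ and $1-a$, the part of $M_a$ connecting different windows has norm at most $c$ mod $O(1)$. This proves $ii)$.
\end{proof}

\subsection{Localization of low energy states}
In this subsection and the next one, $A$ is a fixed large number, and constants may depend on it.

\begin{lemma}\label{l:local}
Let $Z^{1+10\delta}\le R\le Z^A$, $r'=Z^{1+2\delta}$ and $0<\eps<\delta/4$. For $f\in H^1$, mod $\eps L$,
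\begin{equation}\label{e:local}
\|\Pi_Rf\|\le C_\eps\big(\mu_R^{-1}\|Hf\|+[f]_R+Z^\eps\|f\|_{L^2(B_{r'})}\big).
\end{equation}
Moreover, let $\Phi(s)=\min(|s|,s^2)$. There is a sign $\sigma$ such that for $f\in H^{1/2}\cap\Ran\gamma_\sigma$, mod $\eps L+1$,
\begin{equation}\label{e:G}
\|\Pi_Rf\|^2\le C_\eps\big(\langle f,\Phi(H/\mu_R)f\rangle+[f]_R^2+Z^{-3\delta}\|f\|^2\big).
\end{equation}
\end{lemma}

\begin{proof}
Lemma \ref{l:low} and the bound $\|\lo_Rf\|_{L^2(B_{r'})}\lesssim(r'/R)[f]_R$ reduce \eqref{e:local} to the case $f=\Pi_Rf$. Take a radius $r\sim Z^{1+\delta}$, the window $\Pi=\Pi_R\lo_r$ and $a=\eps/A$. Then
\[
\Pi E^{a-1}Hf=(S-M_a)E^a\Pi f-\Pi E^{a-1}W\Pi_rf .
\]
By the adjoint form of Lemma \ref{l:low}, the last term is $O(\mu_r^a\|\Pi_rf\|)$ mod $2g$. Since $(\mu_r/\mu_R)^a\le Z^\eps$, Lemma \ref{l:szego} gives, mod $\eps L/2$,
\begin{equation}\label{e:win}
\|f\|\le C_\eps\big(\mu_R^{-1}\|Hf\|+Z^\eps\|\Pi_rf\|\big).
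\end{equation}

Let $\eta$ be a smooth function on the scale $r'$ that vanishes on $B_{r'/2}$ and equals $1$ outside $B_{r'}$. We have $\D\eta f=\eta Hf+\eta Wf+[\D,\eta]f$. By \eqref{e:Wj}, $\|W\eta|p|^{-1/2}\|\lesssim L\,r'^{-1/2}$. Also $\|[\D,\eta]\|\lesssim\mu_{r'}$. Applying $\Pi_r\D^{-1}$ we obtain
\[
\|\Pi_rf\|\lesssim\|f\|_{L^2(B_{r'})}+\mu_r^{-1}\|Hf\|+LZ^{-\delta/2}\|f\| .
\]
Inserting this into \eqref{e:win} and absorbing the last term proves \eqref{e:local}.

For \eqref{e:G}, the part of $f$ with $|H|>\mu_R$ is controlled by the first term. To the other part apply \eqref{e:local} and Lemma \ref{l:gap}, noting that $r'\mu_R\lesssim LZ^{-8\delta}$.
\end{proof}

\subsection{Charge estimate}
The number of electrons with momentum above $1/R$, and its variance, are
\[
N(R)=\hs{\Pi_RP_+Q}^2-\hs{\Pi_RP_-Q}^2,\qquad\Var(R)=\hs{\Pi_RQ\lo_R}^2 .
\]
By \eqref{e:ext}, $\hs{\Pi_R\psi_n^2Q}^2\lesssim\mu_n/\mu_R$ for $r_n\gtrsim R$. Summing over $n$ gives
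\begin{equation}\label{e:tail}
\hs{\Pi_R(1-\chi_{MR})Q}\lesssim M^{-1/3}\qquad(M\gtrsim1).
\end{equation}

\begin{lemma}\label{l:N}
Uniformly for all $R\ge Z^{1+\delta}$, we have $N(R)=Z-\Ze(R)+O(1)$.
\end{lemma}

\begin{proof}
By Lemma \ref{l:dens}, $\langle\rho^o,\chi_R\rangle=O(1)$. It remains to bound $\tr QP_\pm(\chi_R-\Pi_R)P_\pm Q$. The trace norm of $\chi_R\lo_R$ is $O(1)$, so we may replace $\chi_R-\Pi_R$ by $-\Pi_R(1-\chi_R)\Pi_R$. For small $c$, the operator $(1-\chi_R)^{1/2}\Pi_RP_\pm\chi_{cR}$ has Hilbert-Schmidt norm $O(1)$, by (c). The rest is bounded by \eqref{e:tail}.
\end{proof}

\begin{lemma}\label{l:var}
\begin{itemize}
\item[$i)$] Let $R\ge Z^{1+\delta}$. If $\|\Pi_RQf\|\le\Lambda([f]_R+[Qf]_R)$ mod $k$ on $\Ran\lo_R$, then $\Var(R)\lesssim1+k+\Lambda^2$.
\item[$ii)$] Uniformly for $Z^{1+10\delta}\le R\le Z^A$, we have $\Var(R)=o(L)$.
\end{itemize}
\end{lemma}

\begin{proof}
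Let $R=r_i$, $j\ge i$ and $M=(1+j-i)^2$. The operator $\Delta_j\chi_{Mr_j}Q$ has trace norm $O(M^2)$. It is therefore within $O(1/M)$, in the Hilbert-Schmidt norm, of an operator of rank $M^6$. Together with \eqref{e:tail}, this gives projections $\mathcal F_j\le\Delta_j$ with
\[
\operatorname{rank}\mathcal F_j\le(1+j-i)^{12},\qquad\hs{Q(\Delta_j-\mathcal F_j)}^2\lesssim(1+j-i)^{-4/3}.
\]
Taking $M=1$ instead gives $\hs{\Delta_jQ}\lesssim1$. For $\mathcal F=\sum_{j\ge i}\mathcal F_j$ we conclude that
\[
\hs{Q(\lo_R-\mathcal F)}+\hs{(R|p|)^{1/2}\mathcal F}+\hs{(R|p|)^{1/2}\lo_RQ}\lesssim1 .
\]
Since $\|Q\|\le1$, summing the hypothesis over an orthonormal basis of $\Ran\mathcal F$ adapted to the exceptional subspace proves $i)$.

For $ii)$, take $f\in\Ran\lo_R$ and apply \eqref{e:G} to $\gamma_\sigma f=P_\sigma f-\sigma Qf$. Since $\|H\gamma_\sigma f\|\le\|Hf\|$, Lemma \ref{l:low} gives
\[
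\|\Pi_RQf\|\le C_\eps\big([f]_R+[Qf]_R+Z^{-\delta}\|f\|\big)\quad\text{mod }2\eps L .
\]
Let $R'\sim Z^{A'}$ with $A'$ large and fixed. The rank of $\mathcal F\Pi_{R'}$ is $O(L^{13})$. The argument for $i)$ thus yields $\hs{\Pi_RQ\lo_R\Pi_{R'}}^2\le C\eps L+C_\eps$.

By \eqref{e:tail}, it remains to show that $B=\chi_RQ\lo_{R'}$ satisfies $\hs B\lesssim1$. Let $f\in\Ran\lo_{R'}$ and $\lambda=R'^{-1/2}$. We have $\|\chi_RP_\pm f\|\lesssim(R/R')\|f\|$. By Lemmas \ref{l:gap} and \ref{l:low}, for one of the two signs,
\[
\|\chi_R\gamma_\pm f\|\lesssim\big((R\lambda)^{1/4}+\mu_{R'}/\lambda\big)\|f\|\quad\text{mod }2g+1 .
\]
For large $A'$ we can thus write $B=B_0+B_1$ with $\hs{B_0}\lesssim1$ and $\|B_1\|\le Z^{-2A-4}$. On the other hand, $\hs{\mathbf 1(|p|>Z^2)B}\lesssim1$ by (a) and \eqref{e:global}, while $\mathbf 1(|p|\le Z^2)B$ has trace norm $O(R^2Z^4)$. Hence $\hs{B_1}^2=\tr B_1^*(B-B_0)\lesssim\hs{B_1}+1$.
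\end{proof}

We can now compare $N(R)$ with an index. Let $H_R=\Pi_RH\Pi_R$, acting on $\Ran\Pi_R$.

\begin{lemma}\label{l:index}
Let $R\ge Z^{1+\delta}$ and $\eps>0$, and let $Y$ be a bounded function of $|p|$ with $|Y|\le\frac12E\Pi_R$. Suppose that, for one choice of the sign,
\[
\pm\langle f,(H+Y)f\rangle\ge\eps\mu_R\|\Pi_Rf\|^2-\mu_R\|\lo_Rf\|^2\quad\text{mod $k$ on }H^{1/2}\cap\Ran\gamma_\pm .
\]
Then $\pm\big(n(H_R+Y)-N(R)\big)\le k+C_\eps(1+\Var(R))$.
\end{lemma}

\begin{proof}
We treat the lower sign; the other case is symmetric. Let $\Gamma=\Pi_R\gamma_-\Pi_R$ and $\Gamma'=\mathbf 1(\Gamma>1-\eps')$, with a small $\eps'>0$. Since $\tr\Gamma(1-\Gamma)=\Var(R)$, the trace norm of $\Gamma-\Gamma'$ is at most $\Var(R)/\eps'$. Therefore
\[
N(R)-n(H_R+Y)\le\dim\mathcal V+\Var(R)/\eps',\qquad\mathcal V=\Ran\Gamma'\cap\Ran\mathbf 1(H_R+Y\ge0).
\]
The operator $\Gamma-P_-\Pi_R=\Pi_RQ\Pi_R$ maps $L^2$ to $H^{1/2}$. Hence so does $\Gamma'-P_-\Pi_R$, and $\mathcal V\subset H^{1/2}$.

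For $z\in\mathcal V$ put $f=\gamma_-\Gamma^{-1}z$. Then $\Pi_Rf=z$ and $\|\lo_Rf\|^2\le2\eps'\|z\|^2$. By Lemma \ref{l:low} and the hypothesis, mod $k+2g$,
\[
0\le\langle z,(H+Y)z\rangle\le\langle f,(H+Y)f\rangle+C\sqrt{\eps'}\mu_R\|z\|^2\le(C\sqrt{\eps'}-\eps)\mu_R\|z\|^2 .
\]
For small $\eps'$ this forces $z=0$. So $\dim\mathcal V\le k+2g$.
\end{proof}

\begin{proposition}\label{p:count}
Let $Z^{1+10\delta}\le R_1\le R_2\le\min(R_1Z^\delta,Z^A)$. For every small $\eps>0$,
\[
n(S+3\eps-M_{1/2})-o(L)\le N(R_2)-N(R_1)\le n(S-3\eps-M_{1/2})+o(L).
\]
\end{proposition}

\begin{proof}
We use the subscripts $1,2$ for $R_1,R_2$, and $\Pi$ for the window. Fix a small $\eps_1>0$ and apply \eqref{e:G} at $R_1$ with $\eps_1$. Suppose that $\sigma=+$; the other case is symmetric. We have $\mu_1Z^{-3\delta}=o(\mu_2)$. Multiplying \eqref{e:G} by a small constant, we find $c\in(0,\eps)$ such that, with $\lambda=c\mu_1$,
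\begin{equation}\label{e:Gp}
\langle f,Hf\rangle\ge4\lambda\|\Pi_1f\|^2-\eps\|E^{1/2}\lo_1f\|^2-o(\mu_2)\|f\|^2
\end{equation}
on $\Ran\gamma_+$, mod $\eps_1L+1$. On $\Ran\gamma_-$ we have $H\le0$.

These two inequalities verify the hypothesis of Lemma \ref{l:index} in the following cases:
\begin{itemize}
\item at $R_1$, for both signs, with $Y=-\lambda\Pi_1$ or $Y=-3\lambda\Pi_1$;
\item at $R_2$, for the sign $\pm$, with $Y_\pm=-2\lambda\Pi_1\pm2\eps E\Pi$.
\end{itemize}
By Lemma \ref{l:var}, up to errors $O(\eps_1L)+o(L)$, we obtain
\[
n(H_1-\lambda)=N(R_1)=n(H_1-3\lambda),\qquad n(H_2+Y_+)\le N(R_2)\le n(H_2+Y_-).
\]
By Lemma \ref{l:low}, $2|\langle\Pi_1z,W\Pi z\rangle|\le\lambda\|\Pi_1z\|^2+\eps\|E^{1/2}\Pi z\|^2$ mod $O(1)$. Hence, mod $O(1)$,
\[
H_2+Y_+\le(H_1-\lambda)\oplus\Pi(H+3\eps E)\Pi,\qquad H_2+Y_-\ge(H_1-3\lambda)\oplus\Pi(H-3\eps E)\Pi .
\]
Take indices, multiply the window operators by $E^{-1/2}$ on both sides, and let $\eps_1\to0$.
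\end{proof}

\subsection{Proof of the main results}
Theorem \ref{t:exist} is contained in Proposition \ref{p:exist}.

\begin{proof}[Proof of Theorem \ref{t:flow}]
The left side of \eqref{e:metal} equals $|\langle\nu-\rho,\chi_r\rangle|$. Test \eqref{e:poisson} with the radial extension of $\chi_r$. For $r\sim r_j$ this bounds it by $C\tilde b_j$. By \eqref{e:B}, $\tilde b_j\lesssim L^2(R_*/r)^{9/10}$, which is \eqref{e:metal}.

By \eqref{e:ext}, along a subsequence $\Ze(Z^\tau)/L$ converges locally uniformly on $(1,\infty)$ to a locally Lipschitz function $q_\infty$. By Proposition \ref{p:lower} we may assume that $q_\infty(\tau)\ge c/(\tau-1)$ for $\tau$ close to $1$.

Let $\tau_1>1$ be such that $\beta=4q_\infty(\tau_1)/\tau_1>0$. Choose $\delta<(\tau_1-1)/20$, $\tau_2\in(\tau_1,\tau_1+\delta)$ and $R_i\sim Z^{\tau_i}$. By \eqref{e:vest} and Lemma \ref{l:frozen},
\[
\|M_{1/2}-\beta M_{1/2}^0\|\lesssim\tau_2-\tau_1+o(1).
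\]
Lemma \ref{l:N}, Proposition \ref{p:count} and Lemma \ref{l:szego} now give
\[
\lim_{\tau_2\downarrow\tau_1}\frac{q_\infty(\tau_1)-q_\infty(\tau_2)}{\tau_2-\tau_1}=gF(\beta).
\]
So $q_\infty$ solves \eqref{e:flow} as long as it is positive. The solution of \eqref{e:flow} is unique and stays above $\kappa$. Hence $q_\infty=q$, whatever the subsequence.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
Let $\mathcal N$ be the set of Lemma \ref{l:wegner}, and let $Z\notin\mathcal N$. Fix a large $A>\max(10,\tau_*)$ and a radius $R_1\sim Z^A$. By Theorem \ref{t:flow}, $\Ze(R_1)=(\kappa+o(1))L$. Let $R_2\ge R_1$ be any radius such that $|u_j|\le2\kappa L$ for $R_1\le r_j\le R_2$. We claim that, uniformly in $R_2$,
\begin{equation}\label{e:const}
N(R_2)-N(R_1)=o(L).
\end{equation}
By Lemma \ref{l:N} and \eqref{e:ext}, this gives $u_j=(\kappa+o(1))L$ at $R_2$ and at the next radius. By induction every $R_2$ is then admissible, and the theorem follows.

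To prove \eqref{e:const}, fix a small $\eps>0$. By Lemma \ref{l:wegner}, the last term of \eqref{e:local} at $R_1$ is $o(1)(\mu_1^{-1}\|Hf\|+\|f\|)$. By the adjoint form of Lemma \ref{l:low}, $\|\lo_1Wf\|\le\eps'\mu_1\|f\|$ mod $C_{\eps'}$, for any $\eps'>0$. Hence there is $c=c(\eps)\in(0,1/4)$ such that $H_1$ has at most $2\eps L$ eigenvalues in $[-2c\mu_1,2c\mu_1]$.

On the window, $|\beta_j|\lesssim1/A$. If $A$ was chosen large enough, Lemma \ref{l:frozen} gives $\|M_{1/2}\|\le1/8$. By Lemma \ref{l:low} we then have, mod $C_\eps$,
\[
(H_1-c\mu_1)\oplus\Pi(\D-E/4)\le H_2\le(H_1+c\mu_1)\oplus\Pi(\D+E/4).
\]
The operators on the window have index zero, even after a shift by at most $c\mu_2$. Therefore
\begin{equation}\label{e:n2}
n(H_2+s)=n(H_1)+O(\eps L)\qquad\text{for }|s|\le c\mu_2 .
\end{equation}
In particular, $H_2$ has $O(\eps L)$ eigenvalues in $(-c\mu_2,c\mu_2)$. For $f\in\Ran\lo_2$, Lemma \ref{l:low} now gives, mod $O(\eps L)$,
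\[
c\mu_2\|\Pi_2Qf\|\le\|H_2\Pi_2\gamma_-f\|\le\|Hf\|+\|H\lo_2\gamma_-f\|\lesssim\mu_2\big([f]_{R_2}+[Qf]_{R_2}\big).
\]
By Lemma \ref{l:var}, $\Var(R_2)\le C\eps L+C_\eps$. Since $\eps$ is arbitrary, $\Var(R_2)=o(L)$ uniformly in $R_2$.

Finally, because $\pm H\gamma_\pm\ge0$, Lemma \ref{l:index} applies at $R_2$ with $Y=\pm c\mu_2\Pi_2$ and $k=0$. With \eqref{e:n2} it gives
\[
N(R_2)=n(H_1)+O(\eps L)+o(L).
\]
This holds for $R_2=R_1$ as well, and \eqref{e:const} follows.
\end{proof}

\end{document}
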